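\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\te}{\theta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\tr}{tr}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Spectral determination of nearly round spheroids]{Spectral determination of nearly round spheroids\\ among all open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call an ellipsoid in $\RR^d$ a spheroid if its semiaxes take only two values. We prove that, in every dimension $d\geq2$, spheroids of small eccentricity are determined by their Dirichlet spectrum among all open sets. That is, an open set with the same spectrum as such a spheroid is congruent to it up to a set of zero capacity. No regularity, convexity, connectedness or boundedness is assumed. The same holds for every smooth domain that has the symmetries of the spheroid and is close enough to it.
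\end{abstract}
\maketitle

\section{Introduction}

The Dirichlet spectrum of an open set $\Om\subset\RR^d$ is the spectrum of the operator $-\De$ with form domain $H^1_0(\Om)$. When $\Om$ has finite measure, it consists of the numbers $\la_1\leq\la_2\leq\cdots$, repeated according to multiplicity, for which
\[
\De u_j+\la_ju_j=0\,,\qquad u_j\in H^1_0(\Om)\,,
\]
has a nonzero solution. A domain is \emph{spectrally determined} within a class of open sets if every member of the class with the same spectrum is congruent to it. Deciding which domains have this property is Kac's problem of hearing the shape of a drum~\cite{Kac}.

Not all of them do. There are noncongruent isospectral polygons~\cite{GWW}, and for $d\geq4$ there are noncongruent isospectral convex bodies~\cite{Urakawa,GW}.

The known positive results restrict the class of competitors. Generic analytic domains with suitable reflection symmetries are determined among domains of the same kind~\cite{Zelditch,HZ10}, and axially symmetric plane domains close to a disk admit no nontrivial symmetric isospectral deformations~\cite{DKW}. Among smooth plane domains one can hear certain ovals~\cite{Watanabe} and, by a theorem of Hezari and Zelditch~\cite{HZ22} that rests on the local Birkhoff conjecture~\cite{ADK}, the ellipses of small eccentricity. Enciso and G\'omez-Serrano~\cite{EG} showed that semi-regular polygons are determined among convex piecewise smooth domains with straight corners, and Looi and Sher~\cite{LS} removed the hypothesis on the corners.

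The ball is the exception. For any open set one has
\begin{equation}\label{volume}
|\Om|=\lim_{t\to0^+}(4\pi t)^{d/2}\sum_je^{-\la_jt}\,,
\end{equation}
because $(4\pi t)^{d/2}$ times the diagonal of the heat kernel is at most~$1$ and tends to~$1$ pointwise. The Faber--Krahn inequality then shows that the ball is determined among \emph{all} open sets, up to the removal of a set of zero capacity, which never changes the spectrum. To our knowledge, no other connected set was known to have this property. For $d\geq3$ we know of no earlier example of a convex body, other than a ball, that is determined even among smooth convex bodies.

The purpose of this paper is to give such examples in all dimensions. By a \emph{spheroid} we mean an open solid ellipsoid whose semiaxes take two values. This covers all ellipses for $d=2$, and the prolate and oblate ellipsoids of revolution for $d=3$.

\begin{theorem}\label{T.main}
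For each $d\geq2$ there is $\ep_0>0$ with the following property. Let $E\subset\RR^d$ be a spheroid whose two semiaxes have ratio in $(1,1+\ep_0)$. If $\Om\subset\RR^d$ is any open set with the same Dirichlet spectrum as~$E$, then after a rigid motion $\Om\subset E$ and $E\setminus\Om$ has zero capacity.
\end{theorem}

In particular, if $\Om$ is convex or Lipschitz, it is congruent to~$E$. For $d=2$ and smooth~$\Om$ one recovers the Dirichlet case of the theorem of~\cite{HZ22}, by a proof that uses neither~\cite{HZ22} nor~\cite{ADK}. In fact the integrability of the billiard flow plays no role, and the result extends to an infinite-dimensional family of domains. Write $x=(x',x'')\in\RR^p\times\RR^{d-p}$ with $d/2\leq p<d$, and for a function $f$ on the unit sphere set
\[
T_\ep x:=\big((1-\ep)^{-1/2}x',x''\big)\,,\qquad E_{\ep,f}:=T_\ep\{ry: y\in\Sph,\ 0\leq r<1+f(y)\}\,.
\]
Up to a similarity, Theorem~\ref{T.main} is the case $f=0$ of the following statement.

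\begin{theorem}\label{T.general}
There is an integer $m=m(d)$ such that the conclusion of Theorem~\ref{T.main} holds for $E=E_{\ep,f}$ whenever $0<|\ep|<1/m$, the function $f\in C^\infty(\Sph)$ is invariant under $O(p)\times O(d-p)$, and $\|f\|_{C^m}\leq|\ep|^m$.
\end{theorem}

We now describe the proof. As in~\cite{Kac,Watanabe,EG}, the aim is to single out $E$ as an extremizer under spectral constraints, but here all the eigenvalues serve as constraints. By Hadamard's formula, the shape gradient of~$\la_1$ at~$E$ is $-g$, where
\[
g:=(\pd_\nu u_1)^2\,.
\]
We attach to an arbitrary open set $\Om$ a distance $\de$ to $E$ and a linear functional~$L$ on functions on~$\pd E$. When $\pd\Om$ is a small smooth normal graph over $\pd E$, the number $\de$ is essentially the $H^{1/2}$ norm of the height, and $L$ is essentially integration against the height. If $\Om$ has the volume and the first eigenvalue of~$E$, the positivity of the second variation at the ball forces $L(g)$ to be of size at least~$\de^2$.

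On the other hand, isospectrality makes $L$ quadratically small on the functions
\[
\sum_j c(\sqrt{\la_j})\,(\pd_\nu u_j)^2
\]
with $c$ Lipschitz and decaying. The key point is that every smooth symmetric function on $\pd E$ is \emph{exactly} of this form. This comes from the billiard loops that leave a boundary point and return to it after one reflection. They are not periodic in general, so they produce no singularities of the wave trace, but their length is a coordinate on the boundary modulo symmetries. The representation loses a fixed power of~$\ep$, which we recover by first approximating $g$ to high order with finitely many eigenfunctions. The outcome is $L(g)=o(\de^2)$ as $\ep\to0$, whence $\de=0$.

The trial functions we use go back to Payne, P\'olya and Weinberger~\cite{PPW}. Quadratic estimates for arbitrary open sets near the ball itself were obtained by free boundary methods in~\cite{BDV,BLNP}. The boundary trace of the wave kernel was used in~\cite{HZ12}, at periodic orbits, to study isospectral deformations. Our argument needs the boundary to be one-dimensional modulo symmetries, so it does not cover ellipsoids with three distinct semiaxes. Nor does it treat large eccentricities or Neumann conditions.

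The lower bound for $L(g)$ is proved in Section~\ref{S.ground}. The consequences of isospectrality are derived in Section~\ref{S.variation}, and Section~\ref{S.conclusion} contains the expansion of~$g$ and the end of the proof.

\section{Nearly round domains as extremizers}\label{S.ground}

We argue by contradiction. If Theorem~\ref{T.general} fails for every $m$, there is a sequence of isospectral pairs $E=E_{\ep,f}$ and $\Om$, with $p$ fixed, for which its conclusion is false and
\begin{equation}\label{sequence}
0\neq\ep\to0\,,\qquad \|f\|_{C^m}=O(|\ep|^m)\quad\text{for every }m\,.
\end{equation}
We omit the index of the sequence. Limits and the symbols $o$, $O$ refer to it, constants $C$ do not depend on it, and we discard finitely many terms when needed. Let $u_j$ and $v_j$ be real orthonormal eigenfunctions of $E$ and~$\Om$, the latter extended by zero. We take $u_1>0$ and $v:=v_1\geq0$, and we choose the $u_j$ compatibly with the decomposition of $L^2(E)$ under $O(p)\times O(d-p)$.

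Let $B$ be the unit ball. By~\eqref{volume}, $|\Om|=|E|$. The quantitative Faber--Krahn inequality~\cite{BDV} states that
\[
|\Om|^{2/d}\la_1(\Om)-|B|^{2/d}\la_1(B)\geq c_d\inf_{B'}\bigg(\frac{|\Om\sd B'|}{|\Om|}\bigg)^2,
\]
where $B'$ ranges over the balls of volume $|\Om|$. So, after a translation, $|\Om\sd B|\to0$. The functions $v$ are bounded in $H^1(\RR^d)$, and their $L^2$ mass outside $B$ tends to zero by the Sobolev and H\"older inequalities. Any weak limit is therefore a nonnegative unit vector of $L^2$ that lies in $H^1_0(B)$ and has energy at most $\la_1(B)$. Hence $v$ converges to the ground state of $B$, and it does so strongly in $H^1$ because the energies converge.

Fix a smooth compactly supported radial vector field $X$ with $X(x)=x$ for $|x|\leq2$. The map $a\mapsto\int X(x-a)v^2\,dx$ tends to $-a$ uniformly for $|a|\leq1$. By Brouwer's theorem, a further translation of size $o(1)$ gives
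\begin{equation}\label{center}
\int Xv^2=0=\int_EXu_1^2\,.
\end{equation}
We remain free to rotate $\Om$ about the origin. The rotation will be chosen in Section~\ref{S.variation}, and the results of this section hold for any choice.

Extend the ground state of $B$ to a smooth nonincreasing radial function $w_0$ on~$\RR^d$ that is constant for $r\geq2$ and satisfies $w_0'(r)^2<\gamma:=w_0'(1)^2$ for $r>1$. This is possible because $w_0''(1)=-(d-1)w_0'(1)>0$. Then extend $u_1$ to a smooth function $w$, with $w=w_0$ for $|x|\geq2$ and $w\to w_0$ in $C^\infty$. Thus $E=\{w>0\}$, and $|w|$ is comparable to $\min\{1,\operatorname{dist}(\cdot,\pd E)\}$. We set
\[
z:=v-w\,,\qquad \de^2:=\int_\Om\big(|\nabla z|^2+z^2\big)\,.
\]
It is important that the integral is taken only over $\Om$. We have $\de\to0$ and
\begin{equation}\label{outside}
z=v+|w|\qquad\text{on }\Om\setminus E\,.
\end{equation}

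Given a function $G$ on $\pd E$ with mean $\bar G$, let $\widetilde G:=\bar G+\chi\cdot(G\circ\pi-\bar G)$. Here $\pi$ is the radial projection onto $\pd E$, and $0\leq\chi\leq1$ is a fixed cutoff, supported in an annulus and equal to~$1$ near $\pd B$. Define
\[
L(G):=\int(1_\Om-1_E)\,\widetilde G\,.
\]
Then $L(1)=0$ and $|L(G)|\leq|\Om\sd E|\sup|G|$. The main result of this section is the following.

\begin{proposition}\label{P.lower}
One has $\de>0$, and $L(g)/\de^2$ does not tend to zero.
\end{proposition}

We first show that $\de$ controls $\Om$ in spite of its lack of regularity. Fix $t_0>0$ so small that $\te=x/|x|$ and $t=w(x)$ are coordinates on a neighborhood of $\{|w|\leq t_0\}$.

\begin{lemma}\label{L.rough}
There is $\sigma>2$ such that, for each $0<\eta\leq t_0$:
\begin{enumerate}
\item[(a)] $\|z\|_{H^1(\{w>\eta\})}\leq C_\eta\de$ and $|\{w>\eta\}\setminus\Om|\leq C_\eta\de^\sigma$.
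\item[(b)] $\int_{\Om\sd E}|w|\leq C\de^2$ and $|\Om\sd E|\leq C\de$.
\item[(c)] $\int_{\Om\cap\{|w|\leq\eta\}}z^2\leq C\eta\de^2$.
\item[(d)] $\int_{\Om\setminus E}v^2=o(\de^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\zeta:=z/w$ belongs to $H^1(\{w>\eta\})$, and $\zeta=-1$, $\nabla\zeta=0$ almost everywhere off~$\Om$. So $\|\nabla\zeta\|_{L^2}+\|1_\Om\zeta\|_{L^2}\leq C_\eta\de$ on this set. Since $\Om$ fills at least half of it, the Poincar\'e and Sobolev inequalities give $\|\zeta\|_{H^1}+\|\zeta\|_{L^\sigma}\leq C_\eta\de$ for some $\sigma>2$. This proves~(a).

Next we work on the segments $\{\te\}\times[-t_0,t_0]$. Let $\Om_\te$ be the set of $t$ with $(\te,t)\in\Om$. For almost every $\te$, the function $v$ is absolutely continuous in $t$, with $\pd_tv=1_{\Om_\te}(1+\pd_tz)$. Put
\[
e(\te):=\int_{\Om_\te}(\pd_tz)^2\,dt\,,\qquad M(\te):=|z(\te,t_0)|+\int_{\Om_\te}|\pd_tz|\,dt\,.
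\]
By (a) and the trace theorem,
\begin{equation}\label{Me}
\int_{\Sph}(M^2+e)\,d\te\leq C\de^2\,.
\end{equation}
Let $\tau(\te)$ be the largest zero of $v$ on the segment, with $\tau=-t_0$ if there is none. Almost every point of $(\tau,t_0)$ is in $\Om_\te$, so $|z|\leq M$ on $[\tau,t_0]$. Evaluating at $\tau$ gives $|\tau|\leq M$.

Let $R:=\Om_\te\cap(-t_0,\tau)$. If $R$ is nonempty, then $v(\tau)=0$ and
\[
0\geq v(\tau)-v(-t_0)=|R|+\int_R\pd_tz\,dt\geq|R|-\sqrt{|R|e}\,.
\]
Thus $|R|\leq e$. Integrating $\pd_tv$ from $t\in R$ to $\tau$ also gives $v\leq M$, and hence $|z|\leq M+|t|$, on~$R$. Together with~\eqref{Me}, these bounds prove~(c).

Up to a null set, $\Om\sd E$ meets the segment inside $[-M,M]\cup R$. So the region $|w|\leq t_0$ contributes $O(\de^2)$ to $\int_{\Om\sd E}|w|$. The region $w>t_0$ is controlled by~(a), and on $\Om\cap\{w<-t_0\}$ we have $|w|\leq z^2/t_0$ by~\eqref{outside}. This is the first bound in~(b). The second follows from $|\Om\sd E|\leq C\rho+\rho^{-1}\int_{\Om\sd E}|w|$, valid for small $\rho>0$.

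Finally, by~\eqref{outside} the set $\Om\cap\{w<-\eta/2\}$ has measure at most $C_\eta\de^2$, so the $H^1$ norm of $v=z+w$ on it is at most $C_\eta\de$. Multiplying $v$ by a cutoff function of~$w$ and using the Faber--Krahn inequality, we get $\int_{\{w<-\eta\}}v^2\leq C_\eta\de^{2+4/d}$. As $\eta$ is arbitrary, (d) follows from (c) and~\eqref{outside}.
\end{proof}

A consequence of (b) is that the choice of extension in the definition of $L$ only matters to second order:
\begin{equation}\label{extension}
\int(1_\Om-1_E)\,G=L(G|_{\pd E})+O\big(\|G\|_{C^1(\RR^d)}\de^2\big)\,.
\end{equation}
In what follows we write $Q_\la(a,b):=\int_\Om(\nabla a\cdot\nabla b-\la ab)$.

\begin{proof}[Proof of Proposition~\ref{P.lower}]
If $\de=0$, then $|\Om\sd E|=0$ by Lemma~\ref{L.rough}, so the open set $\Om$ is contained in~$E$. Moreover $u_1=v\in H^1_0(\Om)$, so $u_1$ vanishes quasi-everywhere on $E\setminus\Om$. This set then has zero capacity, contrary to the choice of the sequence. Hence $\de>0$. Suppose now that $L(g)=o(\de^2)$.

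We begin with an identity. The function $r_1:=-(\De+\la_1)w$ vanishes on $E$ and is $O(|w|)$. Expanding $Q_{\la_1}(z,z)$ and using $Q_{\la_1}(v,v)=0$, we obtain
\[
Q_{\la_1}(z,z)+2\int r_1v-\int(1_\Om-1_E)\big(|\nabla w|^2-\la_1w^2\big)=0\,.
\]
By Lemma~\ref{L.rough}(d) and~\eqref{outside}, the integrals $\int r_1v$ and $\int_{\Om\setminus E}(z^2-w^2)$ are $o(\de^2)$. So is $\int_{E\setminus\Om}w^2$, by (a) and~(b). The function $|\nabla w|^2-\widetilde g$ vanishes on $\pd E$ and tends to $|\nabla w_0|^2-\gamma$ in $C^1$, so its quotient by $w$ converges uniformly to
\[
\vartheta:=\frac{|\nabla w_0|^2-\gamma}{w_0}\,.
\]
Using (b) and the assumption on $L(g)$, we arrive at
\begin{equation}\label{second}
\int_\Om|\nabla z|^2-\la_1\int_{\Om\cap E}z^2+\int_{\Om\sd E}\vartheta\,|w|=o(\de^2)\,.
\end{equation}
The function $\vartheta$ equals $2(d-1)\sqrt\gamma$ on $\pd B$. For small $\eta$ it is bounded below by a positive constant on $\{w\leq\eta\}$, while the region $w>\eta$ contributes $o(\de^2)$ to the last integral.

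We now pass to the limit in~\eqref{second}. By (a) and (c), along a subsequence $z/\de$ converges weakly in $H^1_{\rm loc}(B)$ to some $Z\in H^1(B)$, and
\begin{equation}\label{limitZ}
1_{\Om\cap E}\,\frac z\de\to1_BZ\quad\text{in }L^2\,,\qquad \int_B|\nabla Z|^2\leq\liminf\frac1{\de^2}\int_\Om|\nabla z|^2\,.
\end{equation}
To handle the last term of~\eqref{second}, fix a small $\eta$ and use the notation of the previous proof. If $|\tau(\te)|\leq\eta$, the interval between $0$ and $\tau$ lies in $\Om\sd E$ except for a set of measure at most~$e$, and $z(\te,\tau)=-\tau$. Therefore
\[
\int_{-\eta}^\eta1_{\Om\sd E}\,|t|\,dt\geq\frac{\tau^2}2-\eta e\,,\qquad |z(\te,\eta)+\tau|\leq\sqrt{2\eta e}\,.
\]
The set where $|\tau|>\eta$ has measure $o(1)$ by~\eqref{Me}. The traces $z(\cdot,\eta)/\de$ converge strongly in $L^2(\Sph)$, by compactness of the trace map. Moreover, $\vartheta\,dx=\big(2(d-1)+O(\eta)+o(1)\big)\,dt\,d\te$ for $|t|\leq\eta$. Passing to the limit and then letting $\eta\to0$, we find
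\[
\liminf\frac1{\de^2}\int_{\Om\sd E}\vartheta\,|w|\geq(d-1)\int_{\pd B}Z^2\,.
\]
Thus~\eqref{second} yields
\begin{equation}\label{form}
\int_B\big(|\nabla Z|^2-\la_1(B)Z^2\big)+(d-1)\int_{\pd B}Z^2\leq0\,.
\end{equation}

Let us show that $Z=0$. For $\phi\in C^\infty_c(B)$, the function $\phi v/w=\phi+\phi z/w$ lies in $H^1_0(\Om)$ and is supported in~$E$. Hence $Q_{\la_1}(z,\phi v/w)=0$, that is, $Q_{\la_1}(z,\phi)=O(\de^2)$. In the limit, $\De Z+\la_1(B)Z=0$. Next, let $F$ be either $1$ or a component of~$X$. By~\eqref{center}, $\int Fv^2=\int_EFw^2$, and expanding $v=w+z$ gives $\int_{\Om\cap E}Fwz=O(\de^2)$. So
\[
\int_Bw_0Z=0\,,\qquad\int_Bx\,w_0Z=0\,.
\]
Expand $Z=\sum_lR_l(r)Y_l(\te)$ in spherical harmonics, with $R_l$ the regular radial solution. One can take $R_0=w_0$ and $R_1=-w_0'$, so the last two conditions give $Y_0=Y_1=0$. For $l\geq1$ the function $R_l$ has no zeros in $(0,1]$, since $\la_1(B)$ is the lowest eigenvalue, and we take it positive. For $l\geq2$ the Wronskian $r^{d-1}(R_l'R_1-R_lR_1')$ vanishes at $0$ and is strictly increasing, so
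\[
\frac{R_l'(1)}{R_l(1)}>\frac{R_1'(1)}{R_1(1)}=-(d-1)\,.
\]
The left side of~\eqref{form} equals $\sum_{l\geq2}\big(R_l'(1)+(d-1)R_l(1)\big)R_l(1)\|Y_l\|_{L^2}^2$, and therefore $Z=0$.

Now \eqref{limitZ} gives $\int_{\Om\cap E}z^2=o(\de^2)$. Then~\eqref{second} shows that $\int_\Om|\nabla z|^2$ and $\int_{\Om\setminus E}|w|$ are $o(\de^2)$. By (d) and~\eqref{outside}, so is $\int_{\Om\setminus E}z^2$. Adding up, $\de^2=o(\de^2)$, which is absurd.
\end{proof}

\section{Isospectrality and the first variation of the eigenvalues}\label{S.variation}

In this section we estimate the numbers
\[
L_j:=L\big((\pd_\nu u_j)^2\big)\,.
\]
We write $k_j:=\sqrt{\la_j}$, and denote by $A$ positive exponents that depend only on~$d$ and may increase from line to line. By domain monotonicity, $\la_j$ is comparable to $j^{2/d}$.

Elliptic regularity and the nonvanishing of $\nabla u_1$ on $\pd E$ allow us to extend $u_j/u_1$ to a function $h_j$ with $\|h_j\|_{C^3(\RR^d)}\leq C\la_j^A$. Our trial functions are
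\[
\psi_j:=h_jv\in H^1_0(\Om)\,.
\]

\begin{lemma}\label{L.trial}
Let $\la:=\max\{\la_j,\la_k\}$ and $y\in H^1_0(\Om)$. Uniformly in $j$ and $k$,
\begin{align}
\lan\psi_j,\psi_k\ran&=\lan u_j,u_k\ran+O(\la^A\de)\,,\label{gram}\\
Q_{\la_j}(\psi_j,y)&=O\big(\la_j^A\de\|y\|_{H^1}\big)\,,\label{residual}\\
Q_{\la_j}(\psi_j,\psi_k)&=-L(\pd_\nu u_j\,\pd_\nu u_k)+O\big(\la^A\de(\de+|\la_j-\la_k|)\big)\,.\label{hadamard}
\end{align}
\end{lemma}

\begin{proof}
Set $w_j:=h_jw$, which extends $u_j$, so that $\psi_j=w_j+h_jz$. Then~\eqref{gram} follows from $|\Om\s\!d E|\leq C\de$. The function $r_j:=-(\De+\la_j)w_j$ vanishes on $E$, so $|r_j|\leq C\la_j^A|w|$. By~\eqref{outside},
\[
\|r_j\|_{L^2(\Om)}\leq C\la_j^A\de\,,\qquad\int|r_j|\,v\leq C\la_j^A\de^2\,.
\]
As $Q_{\la_j}(\psi_j,y)=Q_{\la_j}(h_jz,y)+\int r_jy$, this gives~\eqref{residual}. Finally,
\begin{multline*}
Q_{\la_j}(\psi_j,\psi_k)=Q_{\la_j}(h_jz,h_kz)+\int(r_j\psi_k+r_k\psi_j)\\
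+(\la_k-\la_j)\int\psi_jw_k-Q_{\la_j}(w_j,w_k)\,.
\end{multline*}
The first two terms are $O(\la^A\de^2)$, and $\int\psi_jw_k=O(\la^A\de)$ for $j\neq k$. The integrand of the last term has zero integral over $E$ and equals $\pd_\nu u_j\,\pd_\nu u_k$ on $\pd E$, so~\eqref{hadamard} follows from~\eqref{extension}.
\end{proof}

Since $\Om$ and $E$ are isospectral, $Q_{\la_j}(\psi_j,v_m)=(\la_m-\la_j)\lan\psi_j,v_m\ran$. Hence \eqref{residual} and~\eqref{hadamard} imply
\begin{gather}
\sum_m\frac{(\la_m-\la_j)^2}{\la_m}\lan\psi_j,v_m\ran^2\leq C\la_j^A\de^2\,,\label{bessel}\\
-L_j=\sum_m(\la_m-\la_j)\lan\psi_j,v_m\ran^2+O(\la_j^A\de^2)\,.\label{single}
\end{gather}
The next estimate requires no information about the gaps in the spectrum.

\begin{proposition}\label{P.trace}
There is an integer $K=K(d)$ such that, for all $c\in C^1([1,\infty))$ with
\[
\|c\|_K:=\sup_{\tau\geq1}\tau^K\big(|c(\tau)|+|c'(\tau)|\big)<\infty\,,
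\]
the series $G:=\sum_jc(k_j)(\pd_\nu u_j)^2$ converges uniformly and $|L(G)|\leq C\|c\|_K\de^2$.
\end{proposition}

\begin{proof}
Let $S_N:=L_1+\dots+L_N$ and $\Gamma:=\la_{N+1}-\la_N$. We claim that
\begin{equation}\label{gapsum}
\Gamma\,|S_N|\leq C\la_N^A\de^2\,.
\end{equation}
For large $K$ this proves the proposition, because summation by parts gives
\[
L(G)=\sum_N\big(c(k_N)-c(k_{N+1})\big)S_N\,,\qquad|c(k_N)-c(k_{N+1})|\leq\|c\|_Kk_N^{-K}\Gamma\,.
\]

To prove the claim, assume $\Gamma>0$ and let $P$ be the orthogonal projection onto the span of $v_1,\dots,v_N$. Consider the $N\times N$ matrices
\[
H_{jk}:=\lan P\psi_j,P\psi_k\ran\,,\qquad V_{jk}:=Q_{\la_j}(P\psi_j,P\psi_k)=Q_{\la_j}(\psi_j,P\psi_k)\,.
\]
Note that $\Gamma\leq C\la_N$, and that $\la_m/(\la_m-\la_j)\leq\la_{N+1}/\Gamma$ for $j\leq N<m$. So, with $\omega:=C\la_N^A\de$ and $C$, $A$ large enough, Lemma~\ref{L.rough}(b) and \eqref{gram}--\eqref{single} give
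\[
|S_N|\leq\omega\,,\qquad \|H-\mathrm{Id}\|\leq\frac\omega\Gamma+\frac{\omega^2}{\Gamma^2}\,,\qquad\|V\|_{\rm tr}\leq\omega\,,\qquad|S_N+\tr V|\leq\frac{\omega^2}\Gamma\,,
\]
where $\|\cdot\|_{\rm tr}$ is the trace norm. If $\Gamma\leq2\omega$, the first bound yields~\eqref{gapsum}. Otherwise $\|H^{-1}-\mathrm{Id}\|\leq6\omega/\Gamma$, and the $P\psi_j$ form a basis of the range of~$P$. In this basis the Dirichlet form has matrix $DH+V$, with $D:=\operatorname{diag}(\la_1,\dots,\la_N)$. Therefore
\[
\sum_{j\leq N}\la_j(\Om)=\tr D+\tr(VH^{-1})\,,
\]
and $\tr(VH^{-1})=0$ by isospectrality. It follows that $|\tr V|\leq6\omega^2/\Gamma$, which again gives~\eqref{gapsum}.
\end{proof}

We also need sharper bounds for finitely many eigenfunctions. Let $n\geq1$ and let $\sqrt\La$ be a positive zero of the Bessel function $J_{n+d/2-1}$. By Siegel's theorem~\cite[\S15.28]{Watson}, $J_\mu$ and $J_{\mu+l}$ have no common positive zeros if $\mu$ is rational and $l$ is a positive integer. So the $\La$-eigenspace of~$B$ is isomorphic to the space of spherical harmonics of degree~$n$. Let $I$ be the set of indices $j$ with $\la_j\to\La$.

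Let $\mathcal H_n$ be the space of homogeneous harmonic polynomials of degree $n$ that depend only on $x'$ if $d\geq3$, and the span of $\operatorname{Re}(x'+ix'')^n$ if $d=2$. This is an irreducible representation of $O(p)\times O(d-p)$, and it occurs once among the harmonics of degree~$n$. Let $I_n\subset I$ index the eigenfunctions of $E$ of this type, which share a single eigenvalue, and put
\[
b_n:=\frac1\La\sum_{j\in I_n}(\pd_\nu u_j)^2\,.
\]

For $n=1$ we always take $\La=\la_2(B)$, so that $I=\{2,\dots,d+1\}$ and $I_1$ has $p$ elements. We now choose the rotation of $\Om$, by requiring that the $d-p$ vectors
\begin{equation}\label{rotation}
\int Xvv_m\,,\qquad m\in I\setminus I_1\,,
\end{equation}
lie in $\{0\}\times\RR^{d-p}$.

\begin{proposition}\label{P.low}
For each $n\geq1$ and $\kappa>0$, one can choose $\La$ so that
\[
\limsup\frac{|\ep|^n|L(b_n)|}{\de^2}\leq\kappa\,.
\]
\end{proposition}

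\begin{proof}
In this proof the error terms may depend on $\La$. By~\eqref{bessel}, each $\psi_k$ with $k\in I$ is within $O(\de)$ in $H^1$ of the span of $\{v_m\}_{m\in I}$. By~\eqref{gram}, the matrix $U_{mk}:=\lan v_m,\psi_k\ran$, $m,k\in I$, is then orthogonal up to $O(\de)$, and
\begin{equation}\label{cluster}
v_m=\sum_{k\in I}U_{mk}\psi_k+O_{H^1}(\de)\,,\qquad m\in I\,.
\end{equation}
Fix $j\in I_n$. By~\eqref{bessel} and~\eqref{single},
\begin{equation}\label{mixing}
-L_j=\sum_{m\in I\setminus I_n}(\la_m-\la_j)U_{mj}^2+O(\de^2)\,.
\end{equation}

\smallskip\noindent\emph{The case $n=1$.} We may assume that each $u_k$, $k\in I$, is odd in one coordinate and even in the others. Say $u_j$ is odd in $x_i$, so $i\leq p$. Inserting~\eqref{cluster} in the $i$th component of~\eqref{rotation}, we get
\[
0=U_{mj}\int_Ex_iu_1u_j+O(\de)\,.
\]
The integral stays away from zero. So $U_{mj}=O(\de)$, and $L_j=O(\de^2)$.

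\smallskip\noindent\emph{The case $n\geq2$, $d\geq3$.} By Hadamard's formula, the eigenvalues with index in $I$ are $\La(1-\ep\mu)+o(\ep)$, where $\mu$ ranges over the eigenvalues of multiplication by $|y'|^2$ compressed to the harmonics of degree~$n$. Consider the component of degrees $n'$ and $n''$ under the two orthogonal groups, where $n'+n''\leq n$. Its elements involve a Jacobi polynomial in $2|y'|^2-1$, and the three-term recurrence gives
\[
\mu=\frac12+\frac{(n'+\frac p2-1)^2-(n''+\frac{d-p}2-1)^2}{2\big((n+\frac d2-1)^2-1\big)}\,.
\]
Since $p\geq2$, this is largest exactly for $(n',n'')=(n,0)$, that is, on $\mathcal H_n$. So $|\la_m-\la_j|\geq|\ep|/C$ in~\eqref{mixing}. By~\eqref{bessel}, $L_j=O(\de^2/|\ep|)$, for any choice of~$\La$.

\smallskip\noindent\emph{The case $n\geq2$, $d=2$.} Here $I=\{j,m\}$. For $k\in I$ one has $\sup(\pd_\nu u_k)^2\to2\La/\pi$. So \eqref{residual}, \eqref{hadamard} and~\eqref{cluster} give
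\[
|\la_m-\la_j|\,|U_{mj}|=|Q_{\la_j}(\psi_j,v_m)|\leq\big(C_0\La+o(1)\big)\de\,,
\]
with $C_0$ independent of~$\La$. We will check that
\begin{equation}\label{splitting}
|\la_m-\la_j|=\big(\beta+o(1)\big)|\ep|^n\,,\qquad\beta\geq c_n\La^n\ \text{ for large }\La\,,
\end{equation}
with $c_n>0$. By~\eqref{mixing}, the upper limit in the statement is then at most $C_0^2\La^{1-n}/c_n$, which is smaller than $\kappa$ for large~$\La$.

In view of~\eqref{sequence}, it is enough to prove~\eqref{splitting} for $f=0$. Let $a>b$ be the semiaxes of the ellipse. At the frequency $k$, separation of variables leads to Mathieu's equation with parameter $q=k^2(a^2-b^2)/4=k^2|\ep|/4+O(\ep^2)$. Its even and odd characteristic values of order $n$ tend to $n^2$ as $q\to0$ and satisfy~\cite[\S28.6]{DLMF}
\[
\alpha^+(q)-\alpha^-(q)=\frac{2q^n}{(2^{n-1}(n-1)!)^2}\,\big(1+o(1)\big)\,.
\]
Let $\xi$ be the radial elliptic coordinate and $\rho:=\sqrt q\,e^\xi$. The boundary is at $\rho=k(a+b)/2$, and the radial equation reads
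\[
(\rho\pd_\rho)^2Y+(\rho^2+q^2\rho^{-2}-\alpha)Y=0\,.
\]
Let $Y(\rho;\alpha,q)$ be the solution with the same leading asymptotics as $J_n(\rho)$ for $\rho\to\infty$. It is analytic in $(\alpha,q)$, and the radial factors of the even and odd eigenfunctions are $Y(\rho;\alpha^\pm(q),q)$ \cite[\S28.20]{DLMF}. If $\rho_*(\alpha,q)$ denotes its zero near $k_0:=\sqrt\La$, the two frequencies solve $k(a+b)/2=\rho_*(\alpha^\pm(q),q)$. Differentiating the radial equation in $\alpha$ and taking the Wronskian with $J_n$, we find
\[
-\pd_\alpha\rho_*(n^2,0)=\frac1{k_0J_n'(k_0)^2}\int_{k_0}^\infty J_n(\rho)^2\,\frac{d\rho}\rho\,,
\]
which is asymptotic to $1/(2k_0)$ as $k_0\to\infty$. Hence
\[
\beta=2k_0\,|\pd_\alpha\rho_*(n^2,0)|\,\frac{2(\La/4)^n}{(2^{n-1}(n-1)!)^2}\,,
\]
and~\eqref{splitting} follows.
\end{proof}

\section{Expansion in squares of eigenfunctions and conclusion of the proof}\label{S.conclusion}

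Parametrize $\pd E$ by $T_\ep\big((1+f(y))y\big)$, $y\in\Sph$, and let $s:=|y'|^2$. We say that a function on $\pd E$ is \emph{symmetric} if it is invariant under $O(p)\times O(d-p)$. By Whitney's theorem on even functions~\cite{Whitney}, the smooth symmetric functions are the smooth functions of $s\in[0,1]$, and the two $C^\infty$ topologies agree. Below, $K$ is the integer of Proposition~\ref{P.trace}.

\begin{proposition}\label{P.range}
Every smooth symmetric function $G$ on $\pd E$ can be written as
\[
G=\sum_jc(k_j)(\pd_\nu u_j)^2\,,\qquad\text{with}\quad\|c\|_K\leq C|\ep|^{-K}\|G\|_{H^{K+1}(0,1)}\,.
\]
\end{proposition}

The proof uses the boundary values of the wave kernel for times close to twice the diameter. Fix $\phi\in C^\infty_c\big((\frac72,\frac92)\big)$ equal to $1$ near~$4$, let $\Phi(\tau):=\int e^{it\tau}\phi(t)\,dt$, and for $x\in\pd E$ set
\begin{gather*}
W(x,k):=\sum_j\big(\Phi(k-k_j)+\Phi(k+k_j)\big)\big(\pd_\nu u_j(x)\big)^2\,,\\
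\ell(x):=2\max_{\bar x\in\pd E}|x-\bar x|\,.
\end{gather*}

\begin{lemma}\label{L.wave}
One has $W(x,k)=k^{(d+3)/2}e^{ik\ell(x)}a(x,k)$, where $a(\cdot,k)$ is symmetric and tends in $C^\infty$ to a constant $a_*\neq0$ as $|\ep|+1/k\to0$.
\end{lemma}

\begin{proof}
Consider the operator that sends Dirichlet data on $\RR\times\pd E$ to the normal derivative of the forward solution of the wave equation. For positive times its kernel is
\[
\mathcal N(t,x,y)=-\sum_j\frac{\sin tk_j}{k_j}\,\pd_\nu u_j(x)\,\pd_\nu u_j(y)\,,
\]
so that
\begin{equation}\label{WN}
W(x,k)=-2\int e^{ikt}\phi(t)\,\pd_t\mathcal N(t,x,x)\,dt\,.
\end{equation}
We use two standard facts about smooth strictly convex domains; see~\cite{AM}, \cite{GM}, \cite[Chapter~XXIV]{Hormander} and, for the boundary trace,~\cite{HZ12}. First, $\mathcal N$ is smooth near $(t,x,y)$ unless $x$ and $y$ are joined by a billiard trajectory or a boundary geodesic of length~$t$. Second, microlocally near a trajectory transversal to the boundary, $\mathcal N$ is the kernel of a classical elliptic Fourier integral operator of order~$1$, associated with the corresponding iterate of the billiard map. The first fact is proved by energy estimates, and the second by solving eikonal and transport equations. At each order these involve finitely many derivatives of the boundary. So along our sequence, which converges smoothly to~$B$, the remainders are uniformly smooth and the phases and symbols converge.

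In the ball, a billiard trajectory or boundary geodesic that returns to its initial boundary point is closed. Its length is $4$ if it runs once back and forth along a diameter, and at least $3\sqrt3>5$ otherwise. By compactness, for $x,y\in\pd E$ close to each other, any connecting ray with length in $[\frac72,\frac92]$ is close to such a double diameter. It therefore has a single reflection, at the unique critical point of $\bar x\mapsto|x-\bar x|+|\bar x-y|$ near~$-x$. This point is a nondegenerate maximum, as it is in the ball. So the critical value $\ell(x,y)$ is smooth, with $\ell(x,x)=\ell(x)$, and the canonical relation is the conormal bundle of $\{t=\ell(x,y)\}$. Modulo a uniformly smooth function,
\[
\mathcal N(t,x,y)=\int_{\RR}e^{i\tau(\ell(x,y)-t)}\,b(x,y,\tau)\,d\tau\,,
\]
where $b$ is a classical elliptic symbol of order $(d+1)/2$.

Substituting this into~\eqref{WN} gives $a=a_0(x)+O(1/k)$ in $C^\infty$, where $a_0$ is a nonzero constant multiple of the principal part of $b$ at $(x,x,1)$. For the ball, $a_0$ is constant by rotational invariance, and the lemma follows.
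\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.range}]
On $\pd E$ we have $|x|=1+\ep s/2+O(\ep^2)$, and so $\ell=4+2\ep s+O(\ep^2)$ in $C^\infty$. Hence
\[
\varsigma:=\frac{\ell-4}{2|\ep|}=\pm s+O(\ep)
\]
is a coordinate on $[0,1]$, uniformly equivalent to $s$, whose range $\Sigma$ is contained in $(-2,2)$. We regard $G$ and $a(\cdot,k)$ as functions on~$\Sigma$.

Let $\mathcal F$ be the space of real functions $F\in H^{K+1}(\RR)$ whose Fourier transform vanishes on $(-1,1)$. The restriction map $\mathcal F\to H^{K+1}(-2,2)$ is onto. By duality, this amounts to the inequality
\[
\|\mu\|_{H^{-K-1}}^2\leq C\int_{|\xi|\geq1}|\xi|^{-2K-2}|\widehat\mu(\xi)|^2\,d\xi
\]
for $\mu\in H^{-K-1}(\RR)$ supported in $[-2,2]$. It holds because the map $\mu\mapsto\widehat\mu|_{(-1,1)}$ is compact and $\widehat\mu$ is entire. In particular, restriction from $\mathcal F$ to $H^{K+1}(\Sigma)$ has a uniformly bounded right inverse.

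For $F\in\mathcal F$ define
\[
\mathcal TF(\varsigma):=\operatorname{Re}\frac1{\pi a_*}\int_1^\infty e^{i\xi\varsigma}\,a\Big(\varsigma,\frac\xi{2|\ep|}\Big)\widehat F(\xi)\,d\xi\,,\qquad\varsigma\in\Sigma\,.
\]
If $a$ were equal to $a_*$, this would be $F|_\Sigma$. By Lemma~\ref{L.wave}, the difference $a(\varsigma,\xi/2|\ep|)-a_*$ tends to zero with all its $\varsigma$-derivatives, uniformly for $\xi\geq1$. Extending it to a periodic function of $\varsigma$ with the same property and expanding in Fourier series, we obtain
\[
\|\mathcal TF-F\|_{H^{K+1}(\Sigma)}\leq o(1)\,\|F\|_{H^{K+1}}\,.
\]
A Neumann series then produces $F\in\mathcal F$ with $\mathcal TF=G$ and $\|F\|_{H^{K+1}}\leq C\|G\|_{H^{K+1}}$.

With $k=\xi/(2|\ep|)$ we have $e^{i\xi\varsigma}a=e^{-4ik}k^{-(d+3)/2}W$. So $G$ has the required form, with
\[
c(\tau):=\operatorname{Re}\frac1{\pi a_*}\int_1^\infty e^{-4ik}k^{-(d+3)/2}\big(\Phi(k-\tau)+\Phi(k+\tau)\big)\widehat F(\xi)\,d\xi\,.
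\]
Since $\Phi$ is a Schwartz function,
\[
\|c\|_K\leq C\int_1^\infty k^K|\widehat F(\xi)|\,d\xi\leq C|\ep|^{-K}\|F\|_{H^{K+1}}\,.\qedhere
\]
\end{proof}

The loss $|\ep|^{-K}$ will be absorbed by means of the next lemma, in which we set $b_0:=g$.

\begin{lemma}\label{L.formal}
For each $n\geq0$ there is an asymptotic expansion $b_n\sim\sum_{l\geq0}\ep^lb_{n,l}(s)$ in $C^\infty([0,1])$, where $b_{n,l}$ is a polynomial of degree at most $n+l$. The polynomial $b_{n,0}$ has degree exactly $n$ and does not depend on the choice of~$\La$.
\end{lemma}

\begin{proof}
Within its symmetry class, the eigenvalue in question is uniformly isolated and carries a single copy of the representation. By~\eqref{sequence}, we may therefore assume that $f=0$. Composition with $T_\ep$ turns the eigenfunctions into those of $\De-\ep\De_{x'}$ on~$B$, and these can be chosen analytic in $\ep$ with values in each $C^m(\overline B)$. The operator $\De_{x'}$ raises the degree in the expansion in spherical harmonics by at most two, and the reduced resolvent of $\De$ preserves that degree. So the coefficient of $\ep^l$ involves only harmonics of degree at most $n+2l$. For $U=u_j\circ T_\ep$ one has $(\pd_\nu u_j)^2=(1-\ep s)(\pd_rU)^2$, which gives the bound on the degrees.

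Finally, $b_{0,0}=\gamma$. For $n\geq1$, $b_{n,0}$ is twice the sum of the squares of an orthonormal basis of $\mathcal H_n\subset L^2(\Sph)$. This is a positive multiple of $s^n$ if $d\geq3$, and of $\cos^2(n\arccos\sqrt s)$ if $d=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.general}]
Fix $\kappa>0$. We construct functions $G_0,\dots,G_K$ such that $G_n=O(\ep^{n+1})$ in $C^\infty$ and, for each $l$, the coefficient of $\ep^l$ in the expansion of $G_n$ is a polynomial of degree at most~$l$. We start with $G_0:=g-\gamma$. Given $G_{n-1}$, Lemma~\ref{L.formal} allows us to write its coefficient of $\ep^n$ as $c_{n0}+\sum_{i=1}^nc_{ni}b_{i,0}$ with constants $c_{ni}$. These do not depend on the eigenvalue $\La$ that defines $b_n$, which we now choose by Proposition~\ref{P.low} so that
\[
\limsup\frac{|c_{nn}\ep^nL(b_n)|}{\de^2}\leq\kappa\,.
\]
Then
\[
G_n:=G_{n-1}-\ep^n\Big(c_{n0}+\sum_{i=1}^nc_{ni}b_i\Big)
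\]
has the required properties, again by Lemma~\ref{L.formal}.

Since $L(1)=0$,
\[
L(g)=L(G_K)+\sum_{1\leq i\leq n\leq K}c_{ni}\,\ep^nL(b_i)\,.
\]
Propositions~\ref{P.trace} and~\ref{P.range} give $L(G_K)=O(|\ep|\de^2)$, and the terms with $i<n$ are $O(|\ep|\de^2)$ by Proposition~\ref{P.low}. Hence $\limsup|L(g)|/\de^2\leq K\kappa$. As $\kappa$ is arbitrary, $L(g)=o(\de^2)$. This contradicts Proposition~\ref{P.lower}, and proves Theorems~\ref{T.main} and~\ref{T.general}.
\end{proof}

\end{document}
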